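\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline\partial}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\DD}{\mathbb D}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[Small eigenvalues of K\"ahler-Einstein manifolds]{Small eigenvalues of degenerating K\"ahler-Einstein manifolds of negative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X_t,g_t)$ be compact K\"ahler-Einstein manifolds of negative scalar curvature that degenerate, as $t\to0$, to a semi-log canonical model with $N$ irreducible components. We prove that exactly $N-1$ nonzero eigenvalues of the Laplacian tend to zero. After multiplication by $|\log|t||$, they converge to the eigenvalues of an explicit weighted graph. We also show that the diameter is comparable to $\log|\log|t||$ unless the limit is log terminal. Both results rest on a formula for the K\"ahler-Einstein potential that is accurate up to a uniformly bounded error. The dimension and the semi-log canonical singularities are arbitrary. For one-parameter families, this extends theorems of Schoen-Wolpert-Yau and Burger on hyperbolic surfaces and confirms an expectation of J.~Cao.
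\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about a degenerating family of canonical metrics is how the degeneration shows in the spectrum. For compact hyperbolic surfaces the answer is classical. Suppose that smooth curves $X_t$ converge to a stable curve with $N$ components. By Schoen-Wolpert-Yau \cite{SWY} and Masur \cite{Ma}, the first $N-1$ nonzero eigenvalues are comparable to $1/|\log|t||$, and the next one stays away from zero. Burger \cite{Bu} identified the leading coefficients with the eigenvalues of a weighted dual graph. These results depend on the explicit form of the metric on a collar.

In higher dimensions the hyperbolic metric is replaced by the K\"ahler-Einstein metric of Aubin and Yau. Its degenerations were studied for normal crossing central fibres in \cite{T,Ru}, and in general by Song \cite{S} and Song-Sturm-Wang \cite{SSW}. They show that the pointed Gromov-Hausdorff limit is the central fibre with its non log terminal locus removed. The part of $X_t$ near that locus collapses and escapes to infinity, and no general model for it is available. Pointed convergence therefore does not determine even the number of small eigenvalues, since an eigenfunction could concentrate in the collapsing part.

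For metrics induced by a K\"ahler form on the total space, the small eigenvalues were estimated by Dai-Yoshikawa \cite{DY} for curves and by Cao \cite{Cao} in all dimensions. Cao \cite[Remark 3.10]{Cao} expects asymptotics like those of hyperbolic surfaces to hold for K\"ahler-Einstein manifolds of general type. We prove this for canonically polarized manifolds and compute the constants.

\begin{definition}
A stable degeneration is a flat projective morphism from a normal variety $\cX$ to a smooth algebraic curve $B$, with a local coordinate $t$ at a point $0\in B$, satisfying the following.
\begin{enumerate}
\item $K=K_{\cX/B}$ is $\mathbb Q$-Cartier and relatively ample.
\item The fibres $X_t$, $t\neq0$, are smooth and connected of dimension $n$, and $X_0$ is semi-log canonical.
\end{enumerate}
For $t\ne0$, $g_t$ denotes the K\"ahler metric on $X_t$ with $\mathrm{Ric}(g_t)=-g_t$, and $\omega_t$ its K\"ahler form.
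\end{definition}

Every algebraic family of canonically polarized manifolds over a punctured curve extends to a stable degeneration after a finite base change \cite{HX}.

Let $Y_1,\dots,Y_N$ be the components of $X_0$. At a general point of an $(n-1)$-dimensional component $\Gamma$ of $Y_\alpha\cap Y_\beta$, the total space has an equation $xy=t^{m_\Gamma}$. For $a\in\mathbb R^N$ put
$$Q(a)=n\sum_{\alpha<\beta}\ \sum_{\Gamma\subset Y_\alpha\cap Y_\beta}\frac{K^{n-1}\cdot\Gamma}{m_\Gamma}(a_\alpha-a_\beta)^2,\qquad |a|^2=\sum_\alpha (K^n\cdot Y_\alpha)\,a_\alpha^2 .$$
Let $0=\mu_0<\mu_1\le\dots\le\mu_{N-1}$ be the eigenvalues of $Q$ with respect to $|\cdot|^2$. Here $\mu_1>0$ because $X_0$ is connected and $S_2$, hence connected in codimension one. Our main result is the following.

\begin{theorem}\label{main1}
Let $0=\lambda_0(t)<\lambda_1(t)\le\cdots$ be the eigenvalues of the Riemannian Laplacian of $(X_t,g_t)$ in a stable degeneration.
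\begin{enumerate}
\item For $1\le k\le N-1$, $\ \lim_{t\to0}|\log|t||\,\lambda_k(t)=\mu_k$.
\item $\liminf_{t\to0}\lambda_N(t)>0$.
\end{enumerate}
In particular, the spectral gap is uniform if and only if $X_0$ is irreducible.
\end{theorem}

If $X_0$ is log terminal, the diameter stays bounded by \cite{S,SSW}. The next theorem gives its growth in all other cases. The corresponding estimate for Calabi-Yau degenerations is due to Li-Tosatti \cite{LT}.

\begin{theorem}\label{main2}
If $X_0$ is not log terminal, there is $C>0$ such that for all small $t\ne0$,
$$C^{-1}\log|\log|t||\le\diam(X_t,g_t)\le C\log|\log|t||.$$
\end{theorem}

Both theorems come from an estimate for the potential. Shrink $B$, and choose sections $\eta_i$ of a multiple $mK$ that give a relative projective embedding. Put $\Omega=(\sum|\eta_i|^2)^{1/m}$ and $\chi=\ddbar\log\Omega$. On $X_t$ we have $\omega_t=\chi+\ddbar\varphi$, where
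\begin{equation}\label{ke}
(\chi+\ddbar\varphi)^n=e^{\varphi}\Omega_t .
\end{equation}

Let $Z$ be a log canonical (lc) center of $(\cX,X_0)$. Define $s(Z)$ so that $s(Z)+1$ is the largest codimension of a boundary stratum mapping onto $Z$ in a dlt modification of $(\cX,X_0)$. For $1\le k\le n$ let
$$\cZ_k=\bigcup_{\dim Z\le n-k}Z,\qquad \cZ'_k=\bigcup_{s(Z)\ge k}Z .$$
Let $T_k$ and $T'_k$ be functions comparable to $1+|\log\dist(\cdot,\cZ_k)|$ and $1+|\log\dist(\cdot,\cZ'_k)|$. Distance is measured in a fixed embedding of $\cX$, and the function is constant if the set is empty.

\begin{theorem}\label{main3}
There is $C>0$ such that on $X_t$, for all small $t\neq0$,
$$\Big|\varphi+\sum_{k=1}^n\log T_k+\sum_{k=1}^n\log T'_k\Big|\le C .$$
\end{theorem}

By the convergence proved in \cite{S,SSW}, the same estimate holds on the regular part of $X_0$. For example, near an isolated non log terminal point $p$ it reads $\varphi=-(n+s(p))\log|\log\dist(\cdot,p)|+O(1)$. The coefficient is $2$ at a node of a curve, $3$ at a simple elliptic surface singularity and $4$ at a surface cusp.

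The estimate in \cite[Proposition 4.1]{SSW} bounds $\varphi$ above by a constant and below by arbitrarily small logarithmic poles. The lower bound was improved to a multiple of a double logarithm in \cite{DGG,SSW2}. Matching bounds were known in cases with an explicit model, such as normal crossings \cite{T,Ru} and certain isolated singularities \cite{DFS,FHJ}.

Our strategy is that of Song-Sturm-Wang. Inversion of adjunction controls $\Omega_t$ on a resolution of the family, barrier functions turn this into a uniform estimate for $\varphi$, and that estimate controls the metric. To reach the collapsing region, the barrier must have exactly the size of $\varphi$. We therefore work on shells where all the $T_k$ and $T'_k$ are roughly constant. A shell has $\Omega_t$-volume at most $C\prod T'_k$ and capacity at most $C\prod T_k^{-1}$. Theorem \ref{main3} says that $e^\varphi$ is comparable to the ratio of these two bounds.

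The lower bound for $\varphi$ uses Ko\l odziej's method \cite{Ko}, with volume computations in the manner of Boucksom-Jonsson \cite{BJ} and Li \cite{Li}. For the upper bound we move a point where $\varphi$ is too large to a part of its shell that carries much volume. This step is an analytic relative of Izumi's theorem (cf.\ \cite{BFJ}), and it uses Koll\'ar's theorem on minimal strata. To pass from potentials to eigenvalues we solve an auxiliary Monge-Amp\`ere equation, an idea taken from Guo-Phong-Song-Sturm \cite{GPSS} and Guedj-T\^o \cite{GT}.

The paper is arranged as follows. In \S2 we construct two birational models of $\cX$, and in \S3 we compare volume with capacity. Theorem \ref{main3} is proved in \S4. In \S5 we obtain a Poincar\'e inequality on the collapsing region and prove Theorem \ref{main2}. Theorem \ref{main1} is proved in \S6.

\section{Stable degenerations and log canonical centers}

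In this section we collect the algebraic input. We assume that $B$ is affine and $X_0$ is singular, and we work over a small disc $|t|\le t_0$. Put $\ell=-\log|t|$. Positive constants $c,C$ are independent of $t$, and $f\asymp f'$ means $cf'\le f\le Cf'$.

We use the following known results.
\begin{enumerate}
\item[(F1)] The pair $(\cX,X_0)$ is log canonical, $\cX$ has canonical singularities, and $\varphi\le C$ \cite[Lemmas 3.2 and 4.6]{SSW}.
\item[(F2)] The function $\varphi$ is smooth on the total space $\cX\setminus X_0$, and $\chi+\ddbar\varphi\ge0$ there \cite{Sch}.
\item[(F3)] An intersection of lc centers is a union of lc centers. The lc centers of a dlt pair with reduced boundary are its strata, that is, the components of intersections of boundary divisors. These intersections are normal, and the pair has simple normal crossings at their generic points \cite[Theorem 4.16, \S4.4]{Kol}.
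\item[(F4)] In a dlt modification, all strata that are minimal among those mapping onto $Z$ have the same dimension. It does not depend on the modification \cite[Theorems 4.40 and 4.45]{Kol}.
\end{enumerate}
The lc centers other than the $Y_\alpha$ lie in $X_0^{\rm sing}$. Their union $\cZ_1$ is the non log terminal locus of $X_0$.

For a closed algebraic set $Z\subset X_0$, choose sections $\sigma_j$ generating $\mathcal I_Z(rK)$ for some $r$, and put $T_Z=C_0-\log\sum|\sigma_j|^2$. Then $T_Z\le C\ell$ and $\ddbar T_Z\le r\chi$. We take $T_k=T_{\cZ_k}$ and $T'_k=T_{\cZ'_k}$, and set
$$\psi=-\sum_k\log T_k-\sum_k\log T'_k .$$
With $C_0$ large, all these functions $T$ are at least $2$, and $\ddbar\psi\ge-\chi/4$.

\begin{lemma}\label{model}
There is a $\mathbb Q$-factorial dlt modification $\nu:(\cY,D)\to(\cX,X_0)$ such that, for every lc center $Z$, the set $\nu^{-1}(Z)$ is a union of components of $D$.
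\end{lemma}

\begin{proof}
Start with a $\mathbb Q$-factorial dlt modification on which every lc center is the image of a boundary component $D_i$. It exists by \cite[Corollary 1.4.3]{BCHM} and \cite[Theorem 1.34]{Kol}. Subtracting a small multiple of the central fibre from the boundary gives a klt pair that is numerically trivial over $\cX$. By \cite{BCHM}, every $\mathbb Q$-divisor then has a minimal model over $\cX$, and only finitely many models occur.

Apply this to $-F_\epsilon$, where $F_\epsilon=\sum\epsilon^{\dim\nu(D_i)}D_i$. We get one $\mathbb Q$-factorial model on which, for a sequence of rational $\epsilon\to0$, the transform $-F'_\epsilon$ is relatively nef and $\mathrm{ord}_{D_i}F'_\epsilon\ge\epsilon^{\dim\nu(D_i)}$ for all $i$.

On this model let $D_Z$ be the sum of the boundary components with image $Z$. If $D_Z=0$, then $\mathrm{ord}_{D_i}F'_\epsilon=O(\epsilon^{\dim Z+1})$ for any $D_i$ with image $Z$, a contradiction. So $D_Z\neq0$.

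Let $p\in X_0$, and let $Z$ be the smallest lc center through $p$, which exists by (F3). For a curve $\gamma$ in the fibre over $p$,
$$0\ge F'_\epsilon\cdot\gamma=\epsilon^{\dim Z}(D_Z\cdot\gamma+O(\epsilon)),$$
so $D_Z\cdot\gamma\le0$. The fibre is connected and meets $D_Z$, so it lies in $D_Z$. Hence the preimage of each lc center is a union of boundary divisors. These are $\mathbb Q$-Cartier, so the property persists on a further $\mathbb Q$-factorial dlt modification.
\end{proof}

Here $D=\sum D_i$ is the reduced central fibre, and $\nu$ is an isomorphism outside $X_0^{\rm sing}$. Let $y_i=-\log|s_{D_i}|\ge1$, for smooth metrics on the $\mathbb Q$-line bundles $\mathcal O(D_i)$. By the Nullstellensatz,
\begin{equation}\label{Ty}
T_Z\asymp1+\sum_{\nu(D_i)\subset Z}y_i
\end{equation}
whenever $Z$ is a union of lc centers.

If $Z'\subsetneq Z$ are lc centers, then $s(Z')>s(Z)$. Indeed, a stratum with image $Z$ meets $\nu^{-1}(Z')$ in a union of smaller strata, one of which has image $Z'$. In particular $\cZ'_1=\cZ_1$.

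Our second model is a log resolution $\tilde\cX$ of $(\cX,X_0)$ that dominates $\cY$. By flattening and resolution of singularities, we can take it to be the blow-up of an ideal whose zero set is $X_0^{\rm sing}$. Let $E_i$ be the components of its central fibre, $A_i\ge0$ their log discrepancies with respect to $(\cX,X_0)$, and $x_i=-\log|s_{E_i}|^2\ge1$. We call the index $i$ \emph{essential} if $A_i=0$.

\begin{lemma}\label{strata}
Let $S$ be a component of $\bigcap_{i\in I}E_i$, where $I$ is a nonempty set of essential indices. Its image $Z$ in $\cX$ is an lc center with $s(Z)\ge|I|-1$. If $Z\subset\cZ_k$, then some $E_i$ with $i\in I$ maps into $\cZ_k$.
\end{lemma}

\begin{proof}
The image of $S$ in $\cY$ is an lc center, hence a stratum, say of codimension $e$. At its generic point $K_\cY+D$ is generated by a product of holomorphic one-forms and $e$ logarithmic one-forms. The pullback has nonzero $|I|$-fold residue along $S$, so $e\ge|I|$. For the last assertion, the preimage of $\cZ_k$ is a union of divisors $E_i$, and only those with $i\in I$ contain $S$.
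\end{proof}

There is a relatively ample divisor $-\sum c_iE_i$, where $c_i>0$ if $E_i$ lies over $X_0^{\rm sing}$ and $c_i=0$ otherwise. Put $T_*=\sum c_ix_i$, so that $T_*\asymp T_{X_0^{\rm sing}}$. After choosing the metrics suitably and scaling the $c_i$, we have on every $X_t$
\begin{equation}\label{Tstar}
\ddbar T_*\le C\chi,\qquad\ddbar(T_*+x_i)\le C\chi .
\end{equation}

\section{Volume and capacity estimates}

In this section we prove a volume-capacity inequality at the natural scale of each part of $X_t$. Recall that
$$\Capa(G)=\sup\Big\{\int_G(\chi+\ddbar u)^n:\ u\in\mathrm{PSH}(X_t,\chi),\ -1\le u\le0\Big\}.$$
We refer to \cite{GZ} for standard facts about capacities.

\begin{definition}
Given numbers $\tau_k,\tau'_k\ge1$, the corresponding shell is
$$\Sigma=\{p\in X_t:\ |\log(T_k/\tau_k)|\le1,\ |\log(T'_k/\tau'_k)|\le1\text{ for all }k\}.$$
We put $v=\prod\tau_k^{-1}$ and $w=\prod\tau'_k$. Thus $e^\psi\asymp v/w$ on $\Sigma$.
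\end{definition}

All constants below are independent of the shell.

We first choose charts on $\cX$. In an affine neighborhood of $p\in X_0$, take general functions $f_k\in\mathcal I_{\cZ_k}\cap\mathfrak m_p$ for $k=1,\dots,n$. Since $\dim\cZ_k\le n-k$, they form a system of parameters on $X_0$ at $p$. Outside $\cZ_k\cup\{p\}$ the differentials of $f_k,\dots,f_n$ can be chosen freely. So the map
$$F_k=(f_k,\dots,f_n)$$
is dominant on every lc center $Z\not\subset\cZ_k$ that meets the neighborhood.

After scaling, $(t,F_1)$ maps a neighborhood $V$ of $p$ properly, with finite fibres, onto the product of a disc and the unit polydisc $\DD^n$. We may assume that $\chi$ has a bounded potential on $V$. On a smaller neighborhood $V'$ we have $|f_k|\le e^{-cT_k}$ for all $k$. Hence
$$F_1(\Sigma\cap V')\subset P:=\{\zeta\in\DD^n:|\zeta_k|\le e^{-c\tau_k}\text{ for all }k\}.$$
Fix finitely many $V'$ covering $X_0$. On subsets of $V'\cap X_t$, the capacity $\Capa$ is comparable to the Bedford-Taylor capacity relative to $V\cap X_t$. The constants are uniform, because the potentials and cut-off functions in the usual proof can be taken from $\cX$.

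\begin{lemma}\label{capupper}
For each $c_1>0$ there is $C$ such that $\Capa\{T_k\ge c_1\tau_k\text{ for all }k\}\le Cv$.
\end{lemma}

\begin{proof}
In $V'$ this set lies in $F_1^{-1}(P)$, with $c$ depending on $c_1$. The relative extremal function of $P$ is
$$h_P=\max\{-1,\max_k(c\tau_k)^{-1}\log|\zeta_k|\},$$
and its Monge-Amp\`ere mass is a constant times $v$. By the comparison principle, the relative capacity of $F_1^{-1}(P)$ is at most the mass of $h_P\circ F_1$. This is at most $Cv$.
\end{proof}

Next cover the central fibre of $\tilde\cX$ by finitely many polydiscs $\{|z_i|<1,\ 0\le i\le n\}$, on each of which $t$ is a constant multiple of $\prod z_i^{b_i}$. We require the coordinates to extend to the polydisc of radius $e^4$, and this larger polydisc to map into some $V'$. In such a chart we write $x_i=-\log|z_i|^2$, which changes the earlier $x_i$ by a bounded amount. Set $A_i=1$ if $b_i=0$, and let $A=\sum A_ix_i$.

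The fibre $X_t$ lies in finitely many cosets of a subtorus $\mathbb T\cong(\CC^*)^n$. By the definition of log discrepancy,
\begin{equation}\label{haar}
\Omega_t\asymp e^{-A}\cdot(\text{Haar measure}).
\end{equation}
A \emph{box} is a set $z^0\cdot\{\lambda\in\mathbb T:|\log|\lambda_i||\le1\}$, where $z^0$ is a point of $X_t$ in the unit polydisc. We cover $X_t$ by boxes with bounded overlap.

\begin{lemma}\label{count}
For $R\ge0$, the boxes that meet $\Sigma\cap\{A\ge R\}$ have total $\Omega_t$-volume at most $Ce^{-R/2}w$.
\end{lemma}

\begin{proof}
Divide a chart according to the order $x_{i_0}\ge x_{i_1}\ge\dots\ge x_{i_e}$ of its essential coordinates. A point is then within $Ce^{-x_{i_j}/2}$ of $E_{i_0}\cap\dots\cap E_{i_j}$. By Lemma \ref{strata}, $x_{i_j}\le C\tau'_j$ on $\Sigma$ for $j\ge1$.

The value of $t$ determines $x_{i_0}$ from the other coordinates. So for given integer parts of the inessential coordinates, at most $C\tau'_1\cdots\tau'_e\le Cw$ boxes occur. The same bound is clear if there is no essential coordinate. Now sum over those integer parts, using \eqref{haar}.
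\end{proof}

\begin{lemma}\label{push}
There is $\gamma>0$ with the following property. Let $\mathbf m$ be the Haar probability measure on a box that meets $\Sigma\cap\{A\le R\}$. For every $k$ and every Borel set $H\subset\DD^{n-k+1}$ of Lebesgue measure $|H|$,
$$\mathbf m(F_k^{-1}(H))\le Ce^{C(\tau_k+R)}|H|^\gamma .$$
\end{lemma}

\begin{proof}
Let $I$ be the set of essential indices in the chart for which $E_i$ does not map into $\cZ_k$. For $i\notin I$ we have $x_i\le C(\tau_k+R)$ on the box. Choose $i_0$ with $b_{i_0}>0$, and take it in $I$ if $I\ne\emptyset$. The fields
$$z_i\partial_i-(b_i/b_{i_0})z_{i_0}\partial_{i_0},\qquad i\ne i_0,$$
form an invariant frame of $\mathbb T$.

Some Jacobian minor $J$ of $F_k$ in this frame, of size $n-k+1$, is not identically zero on $\{z_i=0,\ i\in I\}$. If $I=\emptyset$, this holds because $(t,F_1)$ is finite. Otherwise it follows from Lemma \ref{strata} and the dominance of $F_k$ on lc centers.

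Write $J=\sum c_\alpha z^\alpha$. Let $\mathcal A$ be the finite set of exponents that occur in $J$ and are minimal for the componentwise order. Put $M=\max_{\alpha\in\mathcal A}|(z^0)^\alpha|$. Some $\alpha\in\mathcal A$ involves no index of $I$, so $M\ge e^{-C(\tau_k+R)}$. Also $|J|\le CM$ on the box of twice the size.

Let $b'$ be the primitive integer vector in the direction of $(b_i)$. For $\alpha\in\mathcal A$, the Fourier coefficient of $J(z^0\lambda)$ at the character $\lambda^\alpha$ of $\mathbb T$ is
$$(z^0)^\alpha\sum_{j\ge0}c_{\alpha+jb'}(z^0)^{jb'}=(z^0)^\alpha(c_\alpha+O(|t|^c)).$$
Hence $\sup|J|\ge cM$ on the box. The functions $\log|J/M|$ thus form a relatively compact family of plurisubharmonic functions. Skoda's uniform integrability theorem gives $\gamma'>0$ with
$$\mathbf m\{|J|<\epsilon\}\le C(\epsilon/M)^{\gamma'}.$$

Slice the box along the fields that define $J$. On each slice, the number of isolated points in a fibre of $F_k$ is uniformly bounded, since these fibres form a bounded subanalytic family. The area formula and Fubini's theorem give
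$$\mathbf m(F_k^{-1}(H)\cap\{|J|\ge\epsilon\})\le C\epsilon^{-2}|H|.$$
Take $\epsilon=|H|^{1/4}$, or let $\epsilon\to0$ if $|H|=0$.
\end{proof}

\begin{proposition}\label{volcap}
Every Borel set $G\subset\Sigma$ satisfies
$$\frac{\Omega_t(G)}w\le C\min\Big\{1,\Big(\frac{\Capa(G)}v\Big)^4\Big\}.$$
\end{proposition}

\begin{proof}
We may assume that $G$ is compact and $\theta=\Omega_t(G)/w>0$. Lemma \ref{count} gives $\theta\le C$. Put $R=2\log(C/\theta)\geq1$ with $C$ large. By the same lemma, some box meeting $\Sigma\cap\{A\le R\}$ has $\mathbf m(G)\ge c\theta$. Let $G_1$ be the part of $G$ in this box.

Put $\Lambda_k=C_1(\tau_k+R)$, and define $G_1\supset\dots\supset G_{n+1}$ as follows. Let $H_k$ be the union of those slices of $F_k(G_k)$ in the $\zeta_k$-direction that have area less than $e^{-\Lambda_k}$. Set $G_{k+1}=G_k\setminus F_k^{-1}(H_k)$. These sets are compact, because the area of a slice of a compact set is upper semicontinuous. Since $|H_k|\le Ce^{-\Lambda_k}$, Lemma \ref{push} shows that $G_{n+1}\ne\emptyset$ once the constant $C_1$ is large.

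We need a fact in one variable. Let $h\le0$ be subharmonic on $\DD$, with $h\le-1$ on a compact subset of $\{|\zeta|\le e^{-c\tau_k}\}$ of area at least $e^{-\Lambda_k}$. Then $h\le-c'\tau_k/\Lambda_k$ on the whole of this disc. Indeed, the Green potential of the normalized area measure of the subset is at most $C\Lambda_k$ everywhere and at least $c''\tau_k$ on the disc, and the maximum principle applies.

Now let $h\le0$ be plurisubharmonic on $\DD^n$, with $h\le-1$ on $F_1(G_1)$. Let $h_k(\zeta_k,\dots,\zeta_n)$ be the supremum of $h$ over $|\zeta_i|\le e^{-c\tau_i}$, $i<k$. Since $\tau_k/\Lambda_k\ge c/R$, the fact above shows by induction that $h_k\le-cR^{1-k}$ on $F_k(G_k)$. The last step gives $h\le-cR^{-n}$ on $P$.

The relative extremal function of $F_1(G_1)$ is therefore at most $cR^{-n}h_P$. Comparing masses, $F_1(G_1)$ has capacity at least $cR^{-n^2}v$ in $\DD^n$. Pulling back test functions by $F_1$ gives
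$$\Capa(G)\ge cR^{-n^2}v\ge c\,\theta^{1/4}v.\qedhere$$
\end{proof}

\section{The sharp $C^0$-estimate and proof of Theorem \ref{main3}}

In this section we show that $\varphi-\psi$ is bounded. The lower bound is proved for a more general equation, which will be needed in \S5.

\begin{proposition}\label{lower}
For each $C_1$ there is $C_2$ with the following property. Let $F>0$ be a smooth function on $X_t$ with $\int_\Sigma F^2\Omega_t\le C_1w$ for every shell. Then the solution of $(\chi+\ddbar\phi)^n=Fe^\phi\Omega_t$ satisfies $\phi\ge\psi-C_2$.
\end{proposition}

\begin{proof}
Let $\phi-\psi$ attain its minimum $-M$ at $p$, and assume $M\ge0$. Let $\Sigma$ be the shell with $\tau_k=T_k(p)$ and $\tau'_k=T'_k(p)$. Fix a smooth function $\beta:\mathbb R\to[0,1]$ with $\beta(0)=0$ and $\beta=1$ outside $(-1,1)$. Define the barrier
$$\psi^\sharp=\psi-\epsilon_0\sum_k\big(\beta(\log(T_k/\tau_k))+\beta(\log(T'_k/\tau'_k))\big).$$
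For a small constant $\epsilon_0<1/2$, the function $-\log T-\epsilon_0\beta(\log(T/\tau))$ is convex and decreasing in $T$, with derivative at least $-2/T$. Hence $\ddbar\psi^\sharp\ge-\chi/2$, as $C_0$ is large.

For $0<s\le\epsilon_0$, the open set $U(s)=\{\phi<\psi^\sharp-M+s\}$ contains $p$ and lies in $\Sigma$. Let $0<r<s$, and let $u$ be $\chi$-plurisubharmonic with $-1\le u\le0$. Apply the comparison principle to $\phi$ and $\psi^\sharp-M+s+ru$, and then the Cauchy-Schwarz inequality. This gives
$$r^n\Capa(U(s-r))\le\int_{U(s)}Fe^\phi\Omega_t\le Ce^{-M}v\Big(\frac{\Omega_t(U(s))}w\Big)^{1/2}.$$
By Proposition \ref{volcap}, the function $\kappa(s)=\Capa(U(s))/v$ satisfies
$$r^n\kappa(s-r)\le Ce^{-M}\min\{1,\kappa(s)^2\}.$$
For $s_i=\epsilon_0(1+2^{-i})/4$ we get $\kappa(s_0)\le Ce^{-M}$ and $\kappa(s_{i+1})\le C2^{ni}\kappa(s_i)^2$. If $M$ is large, then $\kappa(s_i)\to0$. This contradicts $\kappa(\epsilon_0/4)>0$.
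\end{proof}

\begin{proposition}\label{upper}
There is $C$ such that $\varphi\le\psi+C$.
\end{proposition}

\begin{proof}
Suppose not. We work on $\cY\setminus D=\cX\setminus X_0$ and pass to subsequences freely.

\smallskip
\noindent\emph{Step 1. Almost maximal points.}
Let $M(r)$ be the maximum of $\varphi-\psi$ over $\{|t|\le t_0,\ \ell\le r\}$. It tends to infinity, and it is $O(\log r)$ by (F1). So for each $j\geq2$ there are arbitrarily large $r$ with $M(jr)\le(1+1/j)M(r)$. We obtain points $p_j$ with $M_j=(\varphi-\psi)(p_j)\to\infty$ and
\begin{equation}\label{pick}
\varphi\le\psi+(1+1/j)M_j\quad\text{on }\{\ell\le j\ell(p_j)\}.
\end{equation}
Put $\tau_k=T_k(p_j)$, $\tau'_k=T'_k(p_j)$ and $\tau'_0=\ell(p_j)$, and define
$$u_j=\frac{\varphi-\psi(p_j)-M_j}{M_j}.$$

Call a sequence $q_j\in\cY\setminus D$ \emph{admissible} if $T_Z(q_j)\asymp T_Z(p_j)$ for every lc center $Z$. Then $\ell(q_j)\asymp\ell(p_j)$ and $\psi(q_j)=\psi(p_j)+O(1)$, so $\limsup u_j(q_j)\le0$ by \eqref{pick}. Call an admissible sequence \emph{good} if $u_j(q_j)\to0$. The sequence $p_j$ is good. By (F2), over any small open subset of $\cX$, the function $u_j$ differs from a plurisubharmonic function by $O(1/M_j)$.

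\smallskip
\noindent\emph{Step 2. A good sequence gives many good points.}
Let $q_j$ be good and converge to $q\in D$. Let $D_i$, $i\in I$, be the components through $q$, and let $h_i$ be a local equation of a Cartier multiple of $D_i$. By (F3) we can complete the $h_i$ to a system of parameters. This gives a finite proper map $h$ from a neighborhood of $q$ onto $\DD^{n+1}$.

Put $\sigma_i=-\log|h_i(q_j)|$ for $i\in I$, so that $\sigma_i\to\infty$. Let $\mathcal R_j\subset\DD^{n+1}$ be the region
$$\sigma_i/4\le-\log|\zeta_i|\le\sigma_i/2\quad(i\in I),\qquad1/4\le|\zeta_i|\le1/2\quad(i\notin I).$$
On $h^{-1}(\mathcal R_j)$ every $y_i$ is comparable to $y_i(q_j)$. By \eqref{Ty}, all sequences in these sets are admissible.

Let $u_j^*(\zeta)$ be the maximum of $u_j$ on $h^{-1}(\zeta)$. Up to an error $o(1)$ it is plurisubharmonic, and it extends across the coordinate hyperplanes because it is bounded above. We have $u^*_j\le o(1)$ on $\mathcal R_j$ and $u_j^*(h(q_j))\ge-o(1)$. Apply Poisson's inequality at $h(q_j)$ to each torus in $\mathcal R_j$. The kernels tend uniformly to $1$. It follows that
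\begin{equation}\label{spread}
u_j^*\to0\ \text{ in measure, for the normalized Haar measure on }\mathcal R_j .
\end{equation}

\smallskip
\noindent\emph{Step 3. Moving to deeper strata.}
Let $y_{(0)}\ge y_{(1)}\ge\cdots$ be the values $y_i$ in decreasing order, followed by $1$'s if necessary. We claim that some good sequence satisfies
\begin{equation}\label{deep}
y_{(k)}(q_j)\ge c\tau'_k
\end{equation}
for all $0\le k\le n$. For $k=0$ this always holds.

Let $e\le n+1$ be maximal such that, along some subsequence, a good sequence satisfies \eqref{deep} for all $k<e$. Suppose that $e\le n$, and put $\sigma=\tau'_e$. By maximality $y_{(e)}(q_j)=o(\sigma)$, so $\sigma\to\infty$. Since $\cZ'_e\subset\cZ'_k$ for $k<e$, there is a set $I_0$ of $e$ indices such that
$$y_i(q_j)\ge c\sigma\quad(i\in I_0),\qquad y_i(q_j)=o(\sigma)\quad(i\notin I_0).$$
Let $S$ be the component of $\bigcap_{i\in I_0}D_i$ through $q=\lim q_j$, and let $Z=\nu(S)$. By \eqref{Ty} for $\cZ'_e$, some $D_i$ with $i\in I_0$ maps into $\cZ'_e$. So $s(Z)\ge e$. By (F4) there is another component $D'$ of $D$ such that a component $S'$ of $S\cap D'$ maps onto $Z$. We will move $q_j$ towards $D'$, nearly along a fibre of $S\to Z$.

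We first fix some algebraic data. On an affine variety, let $\|\cdot\|$ be $2$ plus the norm in a closed embedding. Regular functions are bounded by powers of $\|\cdot\|$, and finite morphisms change $\log\|\cdot\|$ by a bounded factor. On an affine open subset of $S$, or of $\cY$ near $D$, \L ojasiewicz's inequality shows that $\log\|\cdot\|$ is comparable to $1+|\log d|$, where $d$ is the distance to the complement.

Choose a smooth affine open set $U\subset\cY$ that meets $S$ and meets no $D_i$ with $i\notin I_0$. After shrinking it, there is an \'etale map $(z,z'):U\to\CC^{I_0}\times\CC^{n+1-e}$ with $D_i\cap U=\{z_i=0\}$ and $S\cap U=\{z=0\}$. On $U$,
\begin{equation}\label{yz}
y_i=-\log|z_i|+O(\log\|\cdot\|)\quad(i\in I_0),\qquad y_i=O(\log\|\cdot\|)\quad(i\notin I_0).
\end{equation}
For $s\in S\cap U$ and $|z|<\|s\|^{-C}$, the inverse function theorem gives a point $\Phi(s,z)$ near $s$ with coordinates $(z,z'(s))$. It is holomorphic in $(s,z)$, and
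$$\dist(\Phi(s,z),s)\le\|s\|^C|z|,\qquad\|\Phi(s,z)\|\le\|s\|^C .$$

Choose rational functions on $S$ that restrict to a transcendence basis of $\CC(S')$ over $\CC(Z)$. Together with $\nu$ they define a dominant rational map $\pi:S\dashrightarrow W$ of relative dimension one. The map $\nu|_S$ factors through $\pi$, and $S'$ defines a closed point of the complete generic curve. By Riemann-Roch there is $\xi\in\CC(S)$ whose only pole on this curve is that point, and which vanishes at the finitely many other points of the curve outside $U$.

Let $\overline S$ be the normalization of $W\times\mathbb P^1$ in $\CC(S)$, through $(\pi,\xi)$. After shrinking $W$ to an affine open set, we have the following.
\begin{itemize}
\item $\overline S$ is smooth over $W$, and $\overline S\to S$ is a morphism.
\item This morphism sends $\{\xi=\infty\}$ into $S'$.
\item It identifies $\{\xi\ne0,\infty\}$ with an affine open set $S^\circ\subset S\cap U$.
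\end{itemize}
In particular $S^\circ$ is finite over $W\times\CC^*$. The Nullstellensatz on the affine variety $\{\xi\ne0\}\subset\overline S$ gives
\begin{equation}\label{pole}
\dist(s,D')^C\le C\|\pi(s)\|^C/|\xi(s)|\quad\text{when }|\xi(s)|\ge1 .
\end{equation}

Now apply Step 2 to $q_j$. The set $h(S\setminus S^\circ)$ is a proper analytic subset of $\{\zeta_i=0,\ i\in I_0\}$. The projection to this subspace of the probability measure on $\mathcal R_j$ has Lebesgue density at most $e^{o(\sigma)}$. So most points of $\mathcal R_j$ project to distance at least $e^{-o(\sigma)}$ from $h(S\setminus S^\circ)$. All points of $h^{-1}(\mathcal R_j)$ lie within $e^{-c\sigma}$ of $S$. By \eqref{spread}, we may replace $q_j$ by a good sequence with comparable $y_i$ and of the form
$$q_j=\Phi(s_j,z^j),\qquad s_j\in S^\circ,\qquad\log\|s_j\|_{S^\circ}=o(\sigma),\qquad|z^j|\le e^{-c\sigma}.$$

For a small fixed $\epsilon>0$, consider the compact bordered curve
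$$\Gamma_j=\{s\in S^\circ:\ \pi(s)=\pi(s_j),\ |\log|\xi(s)||\le\epsilon\sigma\}.$$
By finiteness, $\log\|s\|\le C\epsilon\sigma$ on $\Gamma_j$. So $\Phi(\cdot,z^j)$ is defined there.

Every sequence in $\Phi(\Gamma_j,z^j)$ is admissible. To see this, fix an lc center $Z'$. If $T_{Z'}(q_j)\ge c\sigma$, then $T_{Z'}$ changes by a bounded factor, by \eqref{Ty} and \eqref{yz}. If $T_{Z'}(q_j)=o(\sigma)$, then it changes by $O(1)$, because the image of $\Phi(\Gamma_j,z^j)$ in $\cX$ lies within $e^{-c\sigma}$ of the single point $\nu(s_j)$.

Thus $u_j\circ\Phi(\cdot,z^j)$ is at most $o(1)$ on $\Gamma_j$, and it is subharmonic up to $o(1)$. It tends to $0$ at $s_j$, where $\log|\xi|=o(\sigma)$. Compare it with affine functions of the harmonic function $\log|\xi|$. The maximum principle shows that its maximum on $\{\log|\xi|=\epsilon\sigma\}$ tends to $0$.

The maximum points give a new good sequence. Its values $y_i$, $i\in I_0$, are comparable to the old ones by \eqref{yz}. By \eqref{pole} it lies within $e^{-c\sigma}$ of $D'$. So it satisfies \eqref{deep} for all $k\le e$. This contradicts the choice of $e$ and proves the claim.

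\smallskip
\noindent\emph{Step 4. Comparing mass with capacity.}
Apply Step 2 to a good sequence that satisfies \eqref{deep} for all $k$. The form $h^*(\bigwedge_{i\in I}d\log\zeta_i\wedge\bigwedge_{i\notin I}d\zeta_i)$ is a section of $K_\cY+D=\nu^*(K_\cX+X_0)$. Its volume form is therefore at most $C\,\Omega\wedge\sqrt{-1}\,dt\wedge d\bar t/|t|^2$. By \eqref{spread}, the set
$$G=h^{-1}(\mathcal R_j)\cap\{u_j>-1/2\}$$
has volume at least $c\prod_{i\in I}\sigma_i\ge c\tau'_0w$ for the latter form. Since $\ell\asymp\tau'_0$ on $G$, there is a fibre on which $G_t=G\cap X_t$ has $\Omega_t(G_t)\ge cw$. By \eqref{ke},
\begin{equation}\label{mass}
\int_{G_t}\omega_t^n\ge ce^{M_j/2}v .
\end{equation}

On this fibre let $\rho=\max_k\max\{-T_k/\tau_k,-T'_k/\tau'_k\}$. It is negative and $C\chi$-plurisubharmonic, and $G_t\subset\{\rho<-c_1\}$ for some constant $c_1>0$. By \eqref{pick}, $\varphi-\psi(p_j)\le3M_j$ on $\{\rho\le-c_1/2\}$ for large $j$. Define
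$$\phi=\max\{\varphi-\psi(p_j),\ 0,\ 8M_j(1+\rho/c_1)\}\quad\text{on }\{\rho<-c_1/2\},$$
and $\phi=8M_j(1+\rho/c_1)$ elsewhere. Then $\phi$ is $CM_j\chi$-plurisubharmonic, $0\le\phi\le8M_j$, and $\phi=\varphi-\psi(p_j)$ near $G_t$. By Lemma \ref{capupper},
$$\int_{G_t}\omega_t^n\le CM_j^n\Capa(G_t)\le CM_j^nv .$$
This contradicts \eqref{mass} for large $j$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main3}.} By Lemma \ref{count}, Proposition \ref{lower} applies with $F=1$. Together with Proposition \ref{upper}, it gives $|\varphi-\psi|\le C$. \hfill$\Box$

\section{Geometric estimates and proof of Theorem \ref{main2}}

In this section we prove a uniform Poincar\'e inequality near $X_0^{\rm sing}$. Gradients and the Laplacian $\Delta=2\tr_{\omega_t}\ddbar$ refer to $g_t$. Functions are integrated against $d\mu=(2\pi)^{-n}\omega_t^n$. We begin with a Schwarz lemma, which now holds without the barrier factor of \cite[Lemma 5.1]{SSW}.

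\begin{lemma}\label{schwarz}
We have $\chi\le C\omega_t$ on $X_t$. Near each compact subset of $X_0^{\rm reg}$ we have $\omega_t\asymp\chi$.
\end{lemma}

\begin{proof}
The Chern-Lu inequality for the map to projective space gives $\Delta\log\tr_{\omega_t}\chi\ge-C-C\tr_{\omega_t}\chi$. Also $\Delta(\psi-\varphi)\ge\tr_{\omega_t}\chi-2n$. Apply the maximum principle to $\log\tr_{\omega_t}\chi+C'(\psi-\varphi)$ with $C'$ large, and use Theorem \ref{main3}. The second assertion then follows from \eqref{ke}.
\end{proof}

Let $T\ge1$ be a smooth function with $\ddbar T\le C\chi$. Then $\Delta T\le C$. Multiply the identity $|\nabla\log T|^2=\Delta T/T-\Delta\log T$ by $f^2$ and integrate by parts. This gives the Hardy inequality
\begin{equation}\label{hardy}
\int f^2|\nabla\log T|^2\le4\int|\nabla f|^2+C\int\frac{f^2}T .
\end{equation}

Call an open set $U\subset X_t$ \emph{$\epsilon$-thin} if $\Omega_t(U\cap\Sigma)\le\epsilon w$ for every shell $\Sigma$.

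\begin{lemma}\label{thin}
For each $\Lambda>0$ there is $\epsilon>0$ such that $\Lambda\int f^2\le\int|\nabla f|^2$ for every Lipschitz function $f$ with compact support in an $\epsilon$-thin set.
\end{lemma}

\begin{proof}
Choose a smooth $F$ with $1\le F\le\epsilon^{-1/2}$, equal to $\epsilon^{-1/2}$ on the support of $f$ and to $1$ outside the thin set. Then $\int_\Sigma F^2\Omega_t\le Cw$, with $C$ independent of $\epsilon$. Let $\phi$ be the solution in Proposition \ref{lower}.

The maximum principle gives $\phi\le\varphi$. By Propositions \ref{lower} and \ref{upper}, the function $u=1+\varphi-\phi$ satisfies $1\le u\le C$, again independently of $\epsilon$. On the support of $f$, the arithmetic-geometric mean inequality gives
$$-\tfrac12\Delta u\ge n(Fe^{\phi-\varphi})^{1/n}-n\ge c\,\epsilon^{-1/(2n)}-n .$$
So $-\Delta u\ge\Lambda u$ there when $\epsilon$ is small. Finally, $\int|\nabla f|^2\ge\int f^2(-\Delta u)/u$ for every positive $u$.
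\end{proof}

\begin{proposition}\label{poincare}
There are $R_0$ and $C$ such that $\int f^2\le C\int|\nabla f|^2$ for every Lipschitz function $f$ on $X_t$ supported in $\{T_*>R_0\}$.
\end{proposition}

\begin{proof}
Let $\Theta$ be the map to Euclidean space whose components are $\log T_*$ and all the $\log(T_*+x_i)$. Let $\epsilon$ be given by Lemma \ref{thin} for $\Lambda=1$. We claim that, if $\delta$ is small and $R_0$ is large, then
$$U=\{T_*>R_0\}\cap\Theta^{-1}(\mathcal C)$$
is $\epsilon$-thin for every open cube $\mathcal C$ of side $\delta$.

Fix a shell, and return to the proof of Lemma \ref{count}. The part where $A\ge R$ has volume at most $Ce^{-R/2}w$. Essential divisors over $X_0^{\rm sing}$ map into $\cZ_1=\cZ'_1$, so $T_*\le C(T'_1+A)$. Take $R_0$ much larger than $R$. Then $R_0\le T_*\le C\tau'_1$ on $U\cap\Sigma\cap\{A\le R\}$.

Suppose that the chart has at least two essential coordinates. Both $T_*$ and $T_*+x_{i_1}$ are at most $C\tau'_1$, and each varies by a factor at most $e^\delta$. So $x_{i_1}$ is confined to an interval of length $C(\delta\tau'_1+1)$, and the count of boxes improves by the factor $C(\delta+1/R_0)$. If the chart has at most one essential coordinate, its volume is at most $C\le Cw/R_0$. Therefore
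$$\Omega_t(U\cap\Sigma)\le C(e^{-R/2}+\delta+R_0^{-1})\,w,$$
which proves the claim.

Choose smooth functions $\eta_\kappa$ on Euclidean space, supported in cubes of side $\delta$, with $\sum\eta_\kappa^2=1$ and $\sum|d\eta_\kappa|^2\le C\delta^{-2}$. Apply Lemma \ref{thin} to each $\eta_\kappa(\Theta)f$ and sum. By \eqref{Tstar} and \eqref{hardy},
$$\int f^2\le\int|\nabla f|^2+\frac C{\delta^2}\int f^2|\nabla\Theta|^2\le\frac C{\delta^2}\int|\nabla f|^2+\frac C{\delta^2R_0}\int f^2 .$$
Increase $R_0$ to absorb the last term.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main2}.} By Cheng's comparison theorem \cite{Ch}, each unit ball supports a function with Rayleigh quotient at most $C(n)$. By Lemma \ref{thin}, there is a fixed $\epsilon$ such that no unit ball is $\epsilon$-thin. So for some shell, Theorem \ref{main3} gives
\begin{equation}\label{ball}
\mu(B_{g_t}(p,1))\ge cv\ge c\,\ell^{-n}.
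\end{equation}

Let $d$ be the distance from $\{T_*\le2R_0\}$, which is nonempty for large $R_0$. For $r\geq0$, Proposition \ref{poincare} applied to $\min\{1,(d-r)_+\}$ gives
$$\mu\{d>r+1\}\le C\mu\{r<d\le r+1\}.$$
Hence $\mu\{d>r\}\le Ce^{-cr}$, and \eqref{ball} forces $d\le C\log\ell$. By Lemma \ref{schwarz}, $\{T_*\le2R_0\}$ is covered by $N$ sets of bounded diameter. Since $X_t$ is connected, its diameter is at most $C\log\ell$.

For the lower bound, apply \eqref{hardy} to each $T_k$ and $T'_k$, with $f$ a cut-off function. By volume doubling, the mean of $|\nabla\psi|^2$ on any ball of radius $2$ is bounded. The local Poincar\'e inequality and Theorem \ref{main3} then bound the mean square oscillation of $\varphi$ on that ball. Since $|\Delta\varphi|\le C$ by Lemma \ref{schwarz}, the mean value inequality bounds the oscillation of $\varphi$ on every unit ball. The constants in these local inequalities depend only on the dimension and the Ricci lower bound \cite{SC}. Thus
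$$\mathrm{osc}_{X_t}\varphi\le C(1+\diam(X_t,g_t)).$$
If $\cZ_1\neq\emptyset$, then $X_t$ contains a point within $|t|^c$ of $\cZ_1$, and there $\varphi\le-\log\ell+C$. Near a fixed point of $X_0^{\rm reg}$, $\varphi$ is bounded. This proves the theorem. \hfill$\Box$

\section{Proof of Theorem \ref{main1}}

In this section we compare eigenfunctions with explicit logarithmic functions. Write $\cE(f,f')=\int\langle\nabla f,\nabla f'\rangle\,d\mu$ and $\cE(f)=\cE(f,f)$.

Since $\cX$ is klt, it has a small projective $\mathbb Q$-factorialization $\cX'$ \cite{BCHM}. This is an isomorphism over the smooth locus and over the generic point of each $\Gamma$. Its central fibre is $\sum Y'_\alpha$, where $Y'_\alpha$ is the strict transform of $Y_\alpha$. Let $\chi'$ be a K\"ahler form on $\cX'$. Fix smooth metrics on the $\mathbb Q$-line bundles $\mathcal O(Y'_\alpha)$, with curvature forms $\theta_\alpha\in2\pi c_1(Y'_\alpha)$. For $a\in\mathbb R^N$ define
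$$f_a=-\frac1{2\ell}\sum_\alpha a_\alpha\log|s_{Y'_\alpha}|^2,\qquad\theta_a=\sum_\alpha a_\alpha\theta_\alpha .$$
The functions $f_a$ are bounded uniformly in $t$, and they converge to $a_\alpha$ locally uniformly on $Y_\alpha\cap X_0^{\rm reg}$. On $X_t$ we have $\ddbar f_a=\theta_a/(2\ell)$. Hence
\begin{equation}\label{pair}
\ell\,\cE(f,f_a)=-\frac n{(2\pi)^n}\int_{X_t}f\,\theta_a\wedge\omega_t^{n-1}.
\end{equation}

\begin{lemma}\label{tight}
We have $\lim_{t\to0}\int f_a^2=|a|^2$, and
$$\lim_{R\to\infty}\limsup_{t\to0}\int_{X_t\cap\{T_*\ge R\}}\chi'\wedge\omega_t^{n-1}=0 .$$
\end{lemma}

\begin{proof}
Fix a smooth $\eta:\mathbb R\to[0,1]$ that is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and put $\eta_R=\eta(T_*/R)$. Choose a smooth $\kappa$ with bounded derivative such that $\kappa\pm\eta$ are convex and decreasing. By \eqref{Tstar},
$$\pm\ddbar\eta_R\le CR^{-1}\chi+\ddbar\kappa(T_*/R).$$
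The right side is a closed semipositive form in the class $CR^{-1}[\chi]$. On the support of $d\eta_R$ we have $|\varphi|\le C\log R$ by Theorem \ref{main3}. Therefore
$$\int\eta_R\,\chi'\wedge(\omega_t^{n-1}-\chi^{n-1})=\sum_{i=0}^{n-2}\int\varphi\,\ddbar\eta_R\wedge\chi'\wedge\omega_t^i\wedge\chi^{n-2-i}=O\Big(\frac{\log R}R\Big).$$
The currents $[X_t]$ converge to $\sum[Y'_\alpha]$, and the preimage of $X_0^{\rm sing}$ is nowhere dense in $\bigcup Y'_\alpha$. The second assertion follows.

For small $t$, write $1-\eta_R=\sum\eta_{R,\alpha}$, where the terms have disjoint supports near the respective $Y_\alpha$. The same computation gives $\int\eta_{R,\alpha}(\omega_t^n-\chi^n)=O(R^{-1}\log R)$. So $\int\eta_{R,\alpha}\,d\mu$ tends to $K^n\cdot Y_\alpha$ as $t\to0$ and then $R\to\infty$. These numbers add up to $\mu(X_t)$, and the first assertion follows.
\end{proof}

\begin{lemma}\label{energy}
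We have $\lim_{t\to0}\ell\,\cE(f_a)=Q(a)$.
\end{lemma}

\begin{proof}
Since $|\varphi|\le C\log\ell$ and $\pm\theta_a\le C\chi'$,
$$\int f_a\,\theta_a\wedge(\omega_t^{n-1}-\chi^{n-1})=\frac1{2\ell}\sum_{i=0}^{n-2}\int\varphi\,\theta_a^2\wedge\omega_t^i\wedge\chi^{n-2-i}=O\Big(\frac{\log\ell}\ell\Big).$$
By \eqref{pair}, and because $\sum Y'_\alpha$ is principal, $\ell\,\cE(f_a)$ converges to
$$-n\Big(\sum a_\alpha Y'_\alpha\Big)^2\cdot K^{n-1}=n\sum_{\alpha<\beta}(a_\alpha-a_\beta)^2\,Y'_\alpha\cdot Y'_\beta\cdot K^{n-1}.$$
Components of $Y'_\alpha\cap Y'_\beta$ that are contracted in $\cX$ contribute zero. The others correspond to the divisors $\Gamma$. On the surface $xy=t^m$, the two branches of $\{t=0\}$ have intersection number $1/m$. So the limit is $Q(a)$.
\end{proof}

\begin{lemma}\label{compact}
Along a sequence $t\to0$, let $f_t$ be smooth functions on $X_t$ with $\int f_t^2\le1$ and $\cE(f_t)\to0$. After passing to a subsequence, there is $a\in\mathbb R^N$ such that
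$$\int(f_t-f_a)^2\to0,\qquad\liminf\ell\,\cE(f_t)\ge Q(a).$$
\end{lemma}

\begin{proof}
Each $Y_\alpha\cap X_0^{\rm reg}$ is connected. By Lemma \ref{schwarz} and Rellich's theorem, a subsequence of $f_t$ converges there in $L^2_{\rm loc}$ to a constant $a_\alpha$.

The gradient of $\eta_{2R_0}$ is bounded and is supported near a compact subset of $X_0^{\rm reg}$. Also $\cE(f_t-f_a)\to0$ by Lemma \ref{energy}. So the energy of $\eta_{2R_0}(f_t-f_a)$ tends to zero. Proposition \ref{poincare} now gives the first assertion.

Let $\hat f_t$ be $f_t$ truncated at the levels $\pm(1+\max|a_\alpha|)$. Then $\hat f_t-f_a$ is uniformly bounded and tends to $0$ in $L^1$ near compact subsets of $X_0^{\rm reg}$. By \eqref{pair} and Lemma \ref{tight}, $\ell\,\cE(\hat f_t-f_a,f_a)\to0$. Finally,
$$\cE(f_t)\ge\cE(\hat f_t)\ge\cE(f_a)+2\cE(\hat f_t-f_a,f_a),$$
and Lemma \ref{energy} gives the second assertion.
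\end{proof}

\noindent{\bf Proof of Theorem \ref{main1}.} Suppose that $\lambda_k(t)\to0$ along some sequence. Apply Lemma \ref{compact} to orthonormal eigenfunctions for $\lambda_0,\dots,\lambda_k$. By Lemma \ref{tight}, the resulting vectors $a^0,\dots,a^k\in\mathbb R^N$ are orthonormal. Hence $k\le N-1$, which proves (2).

Now let $k\le N-1$. Use the functions $f_a$ in the min-max principle. Lemmas \ref{tight} and \ref{energy} give
$$\limsup_{t\to0}\ell\,\lambda_k(t)\le\mu_k .$$
In particular $\lambda_k(t)\to0$. Take a sequence along which $\ell\lambda_k(t)$ tends to its lower limit, and form $a^0,\dots,a^k$ as above. Their span contains a vector $a$ with $|a|=1$ and $Q(a)\ge\mu_k$. The corresponding combination $f_t$ of eigenfunctions has norm one and $\cE(f_t)\le\lambda_k(t)$. By Lemma \ref{compact},
$$\liminf_{t\to0}\ell\,\lambda_k(t)\ge Q(a)\ge\mu_k .$$
This proves (1). \hfill$\Box$

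\end{document}
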